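\documentclass[a4paper,12pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=3cm]{geometry}
\usepackage[shortlabels]{enumitem}
\usepackage{hyperref}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{prop}[thm]{Proposition}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\newtheorem{conj}[thm]{Conjecture}

\newcommand{\Fb}{\mathbb{F}}
\newcommand{\bP}{\mathbb{P}}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cG}{\mathcal{G}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\cM}{\mathcal{M}}
\newcommand{\cN}{\mathcal{N}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\cP}{\mathcal{P}}
\newcommand{\cU}{\mathcal{U}}
\newcommand{\cW}{\mathcal{W}}
\DeclareMathOperator{\md}{mod}
\DeclareMathOperator{\len}{len}
\DeclareMathOperator{\Aut}{Aut}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\Spec}{Spec}

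\title[Almost all curves of large genus are hyperelliptic]{Almost all curves of large genus over a function field are hyperelliptic}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We count rational points of bounded Faltings height on the moduli stack $\cM_g$ over a global function field. For $g\ge400$ and large characteristic, the number of non-hyperelliptic curves of height at most $B$ lies between constant multiples of $B^4$ and $B^{4+\varepsilon}$. There are at least a constant times $B^{4+6/g}$ hyperelliptic curves, so $100\%$ of all curves of genus $g$ are hyperelliptic. The main tool is a bound for the number of moduli of a fibred surface. Over $\mathbb C$ it says that non-hyperelliptic fibrations of genus $g\geq400$ over a fixed curve, with Hodge bundle of degree $h$, depend on at most $4h+O(1)$ parameters. The constant $4$ is optimal.
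\end{abstract}

\maketitle
\setcounter{tocdepth}{1}
\tableofcontents

\section{Introduction}

Over a global function field, the rational points of given height on a moduli stack have their own moduli, and the largest families govern the count. Bejleri, Park and Satriano \cite{BPS} constructed such height moduli for cyclotomic stacks and used them to count all elliptic curves over $\Fb_q(t)$. Han and Park \cite{HP} counted families of hyperelliptic curves with a marked Weierstrass point. Both counts use a weighted projective stack, that is, an equation with freely varying coefficients.

No such equation exists for general curves of large genus, since $\overline M_g$ is of general type for $g\ge24$ \cite{HM,EH}. Han and Park single this out as the obstacle to counting all curves. One expects the rational points to accumulate on special subvarieties, but there are infinitely many candidates and no classification of them. So the first question is the following.

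\begin{center}
\textit{What does a typical curve of genus $g$ over a global field look like?}
\end{center}

We answer it for function fields, when the genus and the characteristic are large. Let $K=\Fb_q(T)$, where $T$ is a smooth projective geometrically connected curve over $\Fb_q$. Curves over $K$ are likewise assumed smooth, projective and geometrically connected. If $C/K$ has minimal regular model $f\colon S\to T$, its \emph{Faltings height} is
\[
h(C)=\deg f_*\omega_{S/T}.
\]
No semistability is assumed, so we count all rational points of $\cM_g$, as in \cite{BPS,ESZB}. Let $\cN_g(K,B)$ be the number of $K$-isomorphism classes of curves of genus $g$ with $q^{h(C)}\le B$. Let $\cN_g^{\rm hyp}(K,B)$ count those which are geometrically hyperelliptic.

\begin{thm}\label{thm:count}
Let $g\ge400$ and $0<\varepsilon<6/g$. There is a constant $p_0(g,\varepsilon)$ such that for every global function field $K$ of characteristic at least $p_0(g,\varepsilon)$ we have, as $B\to\infty$,
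\[
B^{4}\ll \cN_g(K,B)-\cN_g^{\rm hyp}(K,B)\ll B^{4+\varepsilon},
\qquad
\cN_g^{\rm hyp}(K,B)\gg B^{4+6/g}.
\]
In particular
\[
\frac{\cN_g^{\rm hyp}(K,B)}{\cN_g(K,B)}=1+O\big(B^{-6/g+\varepsilon}\big).
\]
The implied constants depend on $g$, $\varepsilon$ and $K$.
\end{thm}

Thus the main term comes from a substack of codimension $g-2$, and the exponent of the secondary contribution is $4$, up to $\varepsilon$. The two lower bounds are elementary; the first comes from double covers of a constant elliptic curve. The content is the upper bound, which must control all other subvarieties of $\cM_g$ at once. It follows from a bound on the dimension of height moduli, which we state using fields of definition.

\begin{defn}
Let $T$ be a smooth projective connected curve of genus $b$ over $\overline\Fb_p$, let $k\supset\overline\Fb_p$ be algebraically closed, and let $C$ be a curve over $k(T)$. The \emph{number of moduli} $\md(C)$ is the least transcendence degree over $\Fb_p$ of an algebraically closed field $k_1\subset k$ such that $C$ descends to $k_1(T)$.
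\end{defn}

\begin{thm}\label{thm:moduli}
Let $g\ge400$ and $p>4g$. Every non-hyperelliptic curve $C$ of genus $g$ over $k(T)$ satisfies
\[
\md(C)\le\Big(4+\frac{72g^2}{p}\Big)h(C)+9g(b+1).
\]
\end{thm}

\begin{cor}\label{cor:complex}
Fix a complex curve $T$ of genus $b$. Consider an algebraic family of relatively minimal non-hyperelliptic fibrations $f\colon S\to T$ of genus $g\ge400$ with $\deg f_*\omega_{S/T}=h$, each isomorphic over $T$ to only finitely many others. Its dimension is at most $4h+9g(b+1)$.
\end{cor}

Here is the idea of the proof. Put $\kappa=\omega_{S/T}^2$, and suppose that $f$ has $\delta=12h-\kappa$ singular fibres, each with one node. The positions of these fibres determine $f$ up to boundedly many parameters, which gives a bound of about $8h$. Each quadratic differential imposes a linear relation on the motion of the singular fibres, unless it vanishes at all the nodes. We bound the differentials that do vanish by restricting them to a generic bicanonical curve through the nodes and applying a linear form of Kneser's addition theorem. Up to small errors, the outcome is
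\[
\md(C)\le 4h+\frac{\delta^2-\delta\kappa-\kappa^2}{12\kappa}.
\]
This is at most $4h$ when $\delta/\kappa$ is at most the golden ratio $1.618\ldots$. For curves without an involution, a slope inequality bounds $\delta/\kappa$ by about $11/7=1.571\ldots$. Double covers, which include the extremal examples, need a separate argument.

The hypothesis $g\ge400$ comes from the small gap between these two constants. We prove nothing for smaller genus, small characteristic or number fields, but we expect the following.

\begin{conj}
For every $g\ge3$ and every global field $K$ of characteristic $0$ or greater than $2g+1$, almost all curves of genus $g$ over $K$, ordered by Faltings height, are hyperelliptic.
\end{conj}

\subsection{Relation to other work}
Theorem \ref{thm:count} belongs to the Batyrev--Manin program for stacks \cite{ESZB}, and passing from dimensions to point counts follows Batyrev's heuristic. Bounding the number of moduli of a surface is a problem going back to Castelnuovo. Catanese \cite{Cat} proved the bound $10\chi+3K^2+108$ for surfaces of general type, and Reider \cite{Rei} obtained bounds near the Miyaoka--Yau line. For curves moving in a linear system on a fixed surface, see \cite{CC}. Rigidity with fixed singular fibres is due to Arakelov \cite{Ara}.

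We use Xiao's method \cite{Xiao}, in the form valid in characteristic $p$ given in \cite{SSZ}. The slope inequalities of Lemma \ref{lem:slope} are variants of known ones: see Konno \cite{Kon}, where the constant $14/3$ appears for trigonal fibrations, Barja--Zucconi \cite{BZ}, and Lu--Zuo \cite{LZ}, who combine Xiao's method with the second multiplication map. The averaging inequality used in Proposition \ref{prop:cover} is known in additive combinatorics \cite{GS}.

\subsection{Outline of the paper}
Section \ref{sec:fib} collects facts on fibred surfaces. Section \ref{sec:mult} derives degree bounds from Kneser's theorem. Section \ref{sec:def} bounds $\md(C)$ in terms of a sheaf of quadratic differentials. Section \ref{sec:key} estimates this sheaf and settles curves without an involution. Section \ref{sec:double} treats double covers and proves Theorem \ref{thm:moduli} and Corollary \ref{cor:complex}. Section \ref{sec:enum} proves Theorem \ref{thm:count}.

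\section{Fibred surfaces and strong slopes}\label{sec:fib}

Throughout, $k$ is algebraically closed of characteristic $p>4g$.

\subsection{Invariants of a fibration}
A \emph{fibration} is a relatively minimal morphism $f\colon Y\to U$ from a smooth projective surface to a smooth projective curve over $k$, whose generic fibre is a smooth curve of genus $g\ge2$. We write $F$ for the class of a fibre and $\omega=\omega_{Y/U}$, which is nef. Let $e_v$ be the Euler number of the fibre over $v$ minus $2-2g$, and put
\[
h=\deg f_*\omega,\qquad \kappa=\omega\cdot\omega,\qquad \delta=\sum_v e_v .
\]
Since $p>2g+1$, there are no Swan conductors or wild fibres, and stable reduction is reached by a tame base change. Hence $h=\chi(\cO_Y)-(g-1)(g(U)-1)$, and
\begin{equation}\label{eq:noether}
12h=\kappa+\delta,\qquad \deg f_*\omega^{n}=\binom n2\kappa+h\quad(n\ge2).
\end{equation}
For $n\ge2$ we have $R^1f_*\omega^n=0$, and the bundle $f_*\omega^n$ is nef \cite[Thm.~4.3]{Kol}.

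We call a singular fibre \emph{small} if $e_v\le2$.

\begin{lem}\label{lem:small}
If $g\ge4$, a small fibre is reduced, and its singularities are one node, two nodes or one cusp. If it contains a $(-2)$-curve, then this curve is unique and contains two nodes of the fibre.
\end{lem}

\begin{proof}
We have $e_v=2(g-p_a(F_{\rm red}))+\sum\mu_x$, where the $\mu_x\ge1$ are the Milnor numbers of the singular points of $F_{\rm red}$. Also
\[
2(g-p_a(F_{\rm red}))=\omega\cdot(F-F_{\rm red})-F_{\rm red}^2,
\]
which is positive if $F$ is not reduced. So a non-reduced small fibre is a multiple of a smooth curve of genus $g-1$. Then $g-2$ divides $g-1$, which is impossible. The remaining claims follow from $\sum\mu_x\le2$.
\end{proof}

\begin{lem}\label{lem:bc}
Let $S\to T$ be a fibration, let $U\to T$ have degree $m$, and let $Y\to U$ be the minimal model of the base change. Then $\kappa(Y)\le m\,\kappa(S)$.
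\end{lem}

\begin{proof}
Let $S'$ be the normalization of $S\times_TU$. On a common resolution of $S'$ and $Y$, let $\Delta$ be the vertical divisor $\omega_{S/T}-\omega_{Y/U}$. Its image on $S'$ is effective, because the conductor and the discrepancy over $Y$ are effective. Since $-\Delta$ is nef over $S'$, the negativity lemma gives $\Delta\ge0$. Hence $m\kappa(S)-\kappa(Y)=\Delta\cdot(\omega_{S/T}+\omega_{Y/U})\ge0$.
\end{proof}

\subsection{Strong slopes}
For a vector bundle $E$ on $U$, let $\deg^+E\ge0$ be the largest degree of a subsheaf. Then $\deg^+E^\vee=\deg^+E-\deg E$ and $h^0(E)\le\deg^+E+\operatorname{rank}E$.

After a high Frobenius pullback, the Harder--Narasimhan quotients of $E$ are strongly semistable \cite[Thm.~2.7]{Lan}. Their slopes, divided by the degree of the pullback, are the \emph{strong slopes} of $E$. They give a canonical decreasing filtration $E^{\ge x}$ of the generic fibre, defined over the perfect closure of $k(U)$. We use the following facts \cite[Thm.~6.1, Cor.~2.5]{Lan}.
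\begin{enumerate}[(S1)]
\item A map $E_1\otimes E_2\to E_3$ sends $E_1^{\ge x}\otimes E_2^{\ge y}$ into $E_3^{\ge x+y}$.
\item We have $\deg E\le\int_0^\infty\dim E^{\ge x}\,dx$. Equality holds if $E$ is nef, that is, if its strong slopes are nonnegative.
\item If the ordinary Harder--Narasimhan slopes of $E$ are nonnegative, its strong slopes are at least $-(\operatorname{rank}E-1)\max(2g(U)-2,0)/p$.
\end{enumerate}

\begin{lem}[Xiao's method]\label{lem:xiao}
Let $A$ be a line bundle on a blowup of $Y$, and let $E\subset f_*A$ be a nonzero subsheaf. Let $d(x)$ be the degree of the moving part of $E^{\ge x}$ on the generic fibre.
\begin{enumerate}[(a)]
\item The strong slopes of $E$ are at most $\omega\cdot A/(2g-2)$.
\item If $\eta\ge0$ and $A+\eta F$ is nef, then $(A+\eta F)^2\ge2\int_{-\eta}^\infty d(x)\,dx$.
\end{enumerate}
\end{lem}

\begin{proof}
On a resolution of a Frobenius base change, each nonzero $E^{\ge x}$ generates a line bundle $A_x\subset A$, and $N_x=A_x-xF$ is nef. Thus $A-xF$ is pseudoeffective, which gives (a). For $y<x$ the class $N_y-N_x-(x-y)F$ is effective, so $N_y^2-N_x^2\ge2(x-y)d(x)$. Sum over the jumps of the filtration and use $(A+\eta F)^2\ge N_{-\eta}^2$.
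\end{proof}

\section{Multiplication maps and degree bounds}\label{sec:mult}

In this section we turn lower bounds for the dimensions of products into upper bounds for degrees.

\subsection{Kneser's theorem}
Call a finite separable field extension $L/L_0$ \emph{primitive} if it has no proper intermediate field. This property survives purely transcendental and purely inseparable extensions of $L_0$. By the linear Kneser theorem \cite{HLX}, nonzero $L_0$-subspaces $V,W$ of a primitive extension satisfy
\begin{equation}\label{eq:kneser}
\dim VW\ge\min\big([L:L_0],\ \dim V+\dim W-1\big).
\end{equation}

\begin{lem}\label{lem:primitive}
Let $W$ be a linear system on a curve $C$ over any field, with $\dim W\ge3$ as a vector space. If $W$ defines a birational map $\varphi$, then the moving part of the divisor of its generic member is the spectrum of a primitive extension.
\end{lem}

\begin{proof}
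The variety of pairs $(P,H)$, where $H$ is a hyperplane through $\varphi(P)$, is irreducible. It is generically \'etale over the space of hyperplanes, since $\varphi$ is generically an immersion. The variety of triples $(P,Q,H)$, with $\varphi(P)\ne\varphi(Q)$ both in $H$, is also irreducible. So the Galois group is $2$-transitive.
\end{proof}

\subsection{Slope inequalities}

\begin{lem}\label{lem:slope}
Let $Y\to U$ be a fibration and let $E=f_*\omega$.
\begin{enumerate}[(a)]
\item We have $4h\le\frac{g+1}{g-1}\kappa$, and so $\delta\le\big(2+\frac6{g-1}\big)\kappa$.
\item If no $E^{\ge x}$ defines a map of degree $2$, then $\delta\le\big(\frac{11}7+\frac{48}{7(g-1)}\big)\kappa$.
\end{enumerate}
\end{lem}

\begin{proof}
Put $n(x)=\dim E^{\ge x}$ and let $e$ be the top strong slope. By \eqref{eq:noether} and Lemma \ref{lem:xiao}(a), $0\le e\le\kappa/(2g-2)$. Clifford's theorem gives $d(x)\ge2n(x)-2$. So $\kappa\ge4(h-e)$ by Lemma \ref{lem:xiao}(b), which proves (a).

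For (b) it suffices to prove $3\kappa\ge14h-16e$. If $E^{\ge x}$ is not birational, then $d(x)\ge3n(x)-3$. If this applies to all $x\ge0$, we get $\kappa\ge6(h-e)$, which is enough. Otherwise let $x_0\ge0$ be the largest $x$ for which $E^{\ge x}$ is birational, and put
\[
\alpha=\int_0^{x_0}n(x)\,dx,\qquad \beta=\int_{x_0}^{e}n(x)\,dx,\qquad x_1=e-x_0 .
\]
Then $h\le\alpha+\beta$, and Lemma \ref{lem:xiao}(b) gives
\begin{equation}\label{eq:X}
\kappa\ge4(\alpha-x_0)+6(\beta-x_1).
\end{equation}

Now let $E_2=f_*\omega^2$. For $x\le x_0$, restrict the square of $E^{\ge x}$ to the generic divisor of $E^{\geq x}$. The kernel has dimension at least $n(x)$. The image has dimension at least $2n(x)-3$, by Lemma \ref{lem:primitive}, \eqref{eq:kneser} and $d(x)\ge2n(x)-2$. Thus $\dim E_2^{\ge2x}\ge3n(x)-3$.

The ratios of elements of $E^{\ge x}$ for $x>x_0$ generate a proper subfield of the function field. So there is $v\in E^{\ge x_0}$ whose ratio to any such element lies outside this subfield. For $w>0$ the space $E_2^{\ge2x_0+w}$ then contains the direct sum of $(E^{\ge x_0+w/2})^2$ and $v\,E^{\ge x_0+w}$. The square of a linear system of dimension $n$ has dimension at least $2n-1$. Since $E_2$ is nef, (S2) gives
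\begin{equation}\label{eq:S}
\kappa+h\ge6(\alpha-x_0)+5\beta-2x_1 .
\end{equation}
Adding \eqref{eq:X} to twice \eqref{eq:S} gives $3\kappa\ge14(\alpha+\beta)-16x_0-10x_1\ge14h-16e$.
\end{proof}

\subsection{Subsheaves of a finite direct image}

\begin{prop}\label{prop:cover}
Over a perfect field, let $\pi\colon D\to U$ be a finite map of degree $d$ from an integral Gorenstein curve, inducing a primitive extension of function fields. Put $G=\frac12\deg\omega_{D/U}$. Let $A$ be a line bundle on $D$ and let $W\subset\pi_*A$ be a subsheaf of rank $n$, with $0<n<d$. Then $G\ge0$ and
\[
\deg W\le\frac nd\deg A-\frac{n(n-1)}{d(d-1)}\,G .
\]
\end{prop}

\begin{proof}
The bundle $\pi_*\cO_D$ has degree $-G$ and embeds in its dual by the trace form, so $G\ge0$. We may assume $W$ saturated. Let $V\subset\pi_*(\omega_{D/U}\otimes A^{-1})=(\pi_*A)^\vee$ be its annihilator. It has rank $d-n$ and degree $\deg W-\deg A+G$. Multiplication maps $W\otimes V$ into the kernel $H$ of the trace $\pi_*\omega_{D/U}\to\cO_U$, which has rank $d-1$ and degree $G$.

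List the strong slopes $w_i$, $v_j$, $s_l$ of $W$, $V$, $H$ in decreasing order, with multiplicity. By (S1) and \eqref{eq:kneser},
\[
s_{i+j-1}\ge w_i+v_j .
\]
So the sum of $w_i+v_j$ along any monotone lattice path from $(1,1)$ to $(n,d-n)$ is at most $G$. A path is determined by the numbers of its points in the $n$ rows. These are arbitrary positive integers with sum $d-1$. By symmetry, a uniformly random path has on average $(d-1)/n$ points in each row, and likewise $(d-1)/(d-n)$ in each column. Averaging gives
\[
\frac{\deg W}{n}+\frac{\deg W-\deg A+G}{d-n}\le\frac{G}{d-1},
\]
which rearranges to the claim.
\end{proof}

\section{Deformations with prescribed bad fibres}\label{sec:def}

In this section we bound the number of moduli by the degree of a vector bundle. We assume $g\ge4$.

\begin{defn}\label{def:J}
Let $Y\to U$ be a fibration with a chosen set of small fibres, and let $z$ be the sum of their $e_v$. Let $\Theta_1,\dots,\Theta_c$ be the $(-2)$-curves in these fibres. Let $Z$ be the part of the critical scheme of $f$ lying in those chosen fibres which contain no $(-2)$-curve. Put
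\[
J=f_*\big(I_Z\otimes\omega^2(-\Theta_1-\dots-\Theta_c)\big)\subset f_*\omega^2 .
\]
\end{defn}

The scheme $Z$ has length $1$ at a node and $2$ at a cusp, so $\len Z=z-2c$. The canonical model of a small fibre has no infinitesimal automorphisms, so $H^1(\Omega^1\otimes\omega)=0$ on it. Hence the conditions defining $J$ are independent, and
\begin{equation}\label{eq:degJ}
\deg J=\kappa+h-z+c .
\end{equation}

Let $C$ be a curve over $k(T)$ with minimal model $S\to T$. Let $\Sigma\subset T(k)$ be a set of points of bad reduction containing every $v$ with $e_v\ge3$. Let $k_0\subset k$ be an algebraically closed field over which the points of $\Sigma$ are rational. Fix a point $\infty\in T(\overline\Fb_p)$ of good reduction.

Choose a connected $\mu_m$-cover $U\to T$ over $k_0$, with $p\nmid m$, which is totally ramified over $\Sigma$ and \'etale outside $\Sigma\cup\{\infty\}$. Take $m$ divisible enough that $C$ acquires stable reduction above $\Sigma$. If $\Sigma$ is empty, take $U=T$. Let $Y\to U$ be the minimal model. Its singular fibres not lying above $\Sigma$ are small, and we choose all of them in Definition \ref{def:J}.

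\begin{prop}\label{prop:def}
The curve $C$ descends to $k_1(T)$ for an algebraically closed field $k_1\subset k$ of transcendence degree at most $\frac1m\deg^+J^\vee+3g$ over $k_0$.
\end{prop}

\begin{proof}
Let $\cU$ be the smooth Deligne--Mumford stack of curves of genus $g$ which are either stable, or integral with one cusp and no other singularity. By Lemma \ref{lem:small}, the relative canonical model $X\to U$ defines a map $\phi\colon[U/\mu_m]\to\cU$. Such maps form a Deligne--Mumford stack locally of finite type over $k_0$ \cite[Thm.~1.2]{HR}. Let $V$ be the reduced closure of $\phi$ in it. Then $\phi$, and hence $C$, descends to an algebraically closed field of transcendence degree $\dim V$ over $k_0$. It suffices to bound the tangent space of $V_k$ at $\phi$, which is a subspace of $H^0(U,\phi^*T_\cU)^{\mu_m}$.

We have $\phi^*\Omega_\cU=f_*(\Omega_{X/U}\otimes\omega)=f_*(\mathfrak j\,\omega^2)$, where $\mathfrak j$ is the Jacobian ideal of $X/U$. Dually there is the standard exact sequence
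\[
0\to(f_*\omega^2)^\vee\to\phi^*T_\cU\to\bigoplus_PT^1_P\to0 .
\]
Here $P$ runs over the singular points of fibres, and $T^1_P$ is the module of first order deformations of $X/U$ at $P$. At a node with equation $xy=u^n$ we have $T^1_P=k[u]/(u^n)$.

Near such a node, the family over $V_k$ has equation $xy=Q(u)$. Here $Q$ is a Weierstrass polynomial over the complete local ring of $V_k$ at $\phi$, which is reduced. Since $\phi$ is the generic point of $V$, the singular points do not split in this family, and those above $\Sigma$ stay above $\Sigma$. Therefore $Q=u^n$ at a node above $\Sigma$. At the point $xy=u^2$ obtained by contracting $\Theta_j$, the discriminant of $Q$ is zero.

So a tangent vector to $V_k$ maps to zero in $T^1_P$ in the first case, and into $uT^1_P$ in the second. These conditions cut out the subsheaf $J^\vee\subset\phi^*T_\cU$. Finally, the invariant part of the direct image of $J^\vee$ on $T$ is a bundle of rank $3g-3$ whose pullback embeds in $J^\vee$. It has at most $\frac1m\deg^+J^\vee+3g$ independent sections.
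\end{proof}

\section{Quadratic differentials through the singular points}\label{sec:key}

We now prove the main estimate.

\subsection{The main inequality}
Keep the notation of Definition \ref{def:J}. Let $\cW\subset J$ be the part of the ordinary Harder--Narasimhan filtration with nonnegative slopes, and put
\[
N=\deg\cW=\deg^+J,\qquad \eta=\frac{3g\max(2g(U)-2,\,0)}p,\qquad \ell=\max(4\kappa-z,\ 2\kappa).
\]

\begin{thm}\label{thm:key}
Suppose $\kappa>0$. Let $r\ge2$, and suppose that the map defined by $\cW$ on the generic fibre, if it is nonconstant, has degree $1$ or at least $r$. Then
\[
\deg^+J^\vee\le\frac{11z-13\kappa}{12}+\max\Big(\frac{\ell^2}{12\kappa},\frac\ell{2r}\Big)+\frac{3\kappa}{2g-2}+6g\eta .
\]
\end{thm}

\begin{proof}
By \eqref{eq:degJ} and $12h\ge\kappa+z$, we have $\deg^+J^\vee\le N-c+(11z-13\kappa)/12$. Put
\[
z'=z-\tfrac32c,\qquad \ell'=\max(4\kappa-z',2\kappa).
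\]
Then $\ell\le\ell'\le\min(4\kappa,\ell+\frac32c)$. As functions of $\ell\in[0,4\kappa]$, both terms in the maximum have derivative at most $2/3$. So it suffices to prove
\begin{equation}\label{eq:goal}
N\le\max\Big(\frac{\ell'^2}{12\kappa},\frac{\ell'}{2r}\Big)+\frac{3\kappa}{2g-2}+6g\eta .
\end{equation}
By Lemma \ref{lem:xiao}(a) and (S3), the strong slopes of $\cW$ lie between $-\eta$ and $\nu:=\kappa/(g-1)$. In particular \eqref{eq:goal} holds if $\cW$ has rank at most one. Assume that its rank is at least two.

\smallskip
\emph{Step 1: the fixed curve.}
Let $\Gamma$ be the divisorial part of the base locus of $\cW$ on $Y$. It contains every $\Theta_j$. Put $M=2\omega-\Gamma$, and define $x$ and $u$ by
\[
\omega\cdot M=x\kappa,\qquad M^2=x^2\kappa-u .
\]
We have $x\le2$ because $\omega$ is nef, $x\ge0$ by Lemma \ref{lem:xiao}(a), and $u\ge0$ by the Hodge index theorem. As sections of $M$, the sections of $\cW$ vanish on the residual scheme $Z_0\subset Z$, which has length $\len Z-\len(Z\cap\Gamma)$. We claim that
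\begin{equation}\label{eq:fixed}
x^2\kappa-\len Z_0-\tfrac12u\le\tfrac12x\ell' .
\end{equation}
This is clear if $x\kappa\le\ell'/2$. So suppose $x\kappa>\ell'/2$. Then $x>1$, and hence $\omega\cdot\Gamma=(2-x)\kappa<\kappa$.

Let $\Gamma_i$ be a component of $\Gamma$ other than the $\Theta_j$, and suppose it meets $c_i$ of the $\Theta_j$. We show that
\begin{equation}\label{eq:component}
\len(Z\cap\Gamma_i)+\tfrac12c_i\le2\,\omega\cdot\Gamma_i .
\end{equation}
If $\Gamma_i$ is vertical and the left side is nonzero, then by Lemma \ref{lem:small} the left side is at most $2$ and $\omega\cdot\Gamma_i\ge1$. If $\Gamma_i$ is horizontal, its degree over $U$ is at most $4g-4<p$. So $df$ gives a nonzero section of $\omega_{\Gamma_i/U}$. This section vanishes on $Z\cap\Gamma_i$, so
\[
\len(Z\cap\Gamma_i)\le\omega\cdot\Gamma_i+\Gamma_i^2 .
\]
The Hodge index theorem for $\Gamma_i+\frac12\sum_j(\Gamma_i\cdot\Theta_j)\Theta_j$ gives
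\[
\Gamma_i^2+\tfrac12c_i\le(\omega\cdot\Gamma_i)^2/\kappa\le\omega\cdot\Gamma_i .
\]
This proves \eqref{eq:component}.

Let $c'$ be the number of $\Theta_j$ which meet another component of $\Gamma$. Summing \eqref{eq:component} with multiplicities gives $\len(Z\cap\Gamma)+\frac12c'\le(4-2x)\kappa$. Each of the other $\Theta_j$ has $M\cdot\Theta_j\ge2$. The $\Theta_j$ are orthogonal classes of square $-2$ in the negative definite space $\omega^\perp$, so $u\ge2(c-c')$. Hence
\[
\len Z_0+\tfrac12u\ \ge\ \len Z+\tfrac12c-(4-2x)\kappa\ =\ z'-(4-2x)\kappa .
\]
So the left side of \eqref{eq:fixed} is at most $\ell'-(2-x)x\kappa$. This is at most $x\ell'/2$ because $x\kappa>\ell'/2$.

\smallskip
\emph{Step 2: the base points.}
Blow up the remaining base points, with multiplicities $m_i$, to get a surface $Y'$ on which $\cW$ generates a line bundle $A$. Since $Z_0$ has length at most $2$ at each point, $\len Z_0\le\sum m_i$. Put
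\[
d=A\cdot F\le4g-4,\qquad G=\tfrac12A\cdot(A+\omega_{Y'/U}),\qquad u'=u+\sum m_i(m_i-1).
\]
Then $A^2=x^2\kappa-u'-\sum m_i$. With \eqref{eq:fixed} we obtain
\begin{equation}\label{eq:AG}
A^2+\tfrac12u'\le\tfrac12x\ell',\qquad 2G=x(x+1)\kappa-u' .
\end{equation}
The class $A+\eta F$ is nef, since the strong slopes of $\cW$ are at least $-\eta$.

\smallskip
\emph{Step 3: maps of degree at least $r$.}
In this case a subsystem of dimension $n$ has moving part of degree at least $r(n-1)$. Lemma \ref{lem:xiao}(b) gives
\[
2r(N-\nu)\le A^2+2d\eta\le\ell'+8g\eta,
\]
and \eqref{eq:goal} follows.

\smallskip
\emph{Step 4: birational maps.}
Let $\cW$ have rank $n+1$. Then $2\le n<d$. Let $U_e\to U$ be a Frobenius cover of degree $p^e$. Twist the pullbacks of $\cW$ and $A$ by a line bundle of degree $\lceil p^e\eta\rceil+2g(U)$ on $U_e$, and call the results $\cW_e$ and $A_e$. The slopes of $\cW_e$ are at least $2g(U)$, so it is globally generated.

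Over the perfect closure of the function field of $H^0(\cW_e)$, let $D\subset Y'\times_UU_e$ be the divisor of the generic section. The surface $Y'\times_UU_e$ is integral and Gorenstein, and the linear system has no base points. So $D$ is an irreducible Gorenstein curve, finite of degree $d$ over $U_e$. By Lemma \ref{lem:primitive} it is integral and gives a primitive extension.

The generic section of $\cW_e$ vanishes nowhere on $U_e$. The quotient of $\cW_e$ by it has rank $n$ and degree at least $p^eN$, and it embeds in the direct image of $A_e|_D$. Moreover
\[
\deg A_e|_D=p^e(A^2+2d\eta)+O(1),\qquad \tfrac12\deg\omega_{D/U_e}\ge p^eG .
\]
Put $t=n/d$ and $\theta=1-1/n$, so that $\frac{n(n-1)}{d(d-1)}\ge\theta t^2$. Apply Proposition \ref{prop:cover}, divide by $p^e$ and let $e\to\infty$. This gives
\[
N-2n\eta\le tA^2-\theta t^2G .
\]
Put $y=tx/2$. Using \eqref{eq:AG}, $\theta t\le1$ and $x(x+1)\ge\frac32x^2$, we find
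\[
tA^2-\theta t^2G\le y\ell'-3\theta\kappa y^2\le\frac{\ell'^2}{12\theta\kappa}.
\]
Thus $N\le\ell'^2/(12\kappa)+N/n+6g\eta$. Finally $N\le(n+1)\nu$ gives $N/n\le\frac32\nu$, and \eqref{eq:goal} follows.
\end{proof}

\subsection{Bounds for the number of moduli}
For the rest of the paper put $\epsilon_p=72g^2/p$. The symbols $h,\kappa,\delta$ now denote the invariants of the minimal model $S\to T$ of a curve $C$ over $k(T)$.

\begin{cor}\label{cor:key}
Let $C$ be a curve of genus $g$ over $k(T)$.
\begin{enumerate}[(a)]
\item If $g\ge150$, then $\md(C)\le\max(4h,\ 0.64\,\delta)+\epsilon_ph+3g+9gb$.
\item If $g\ge400$ and $C$ has no involution defined over $k(T)$, then $\md(C)\le4h+\epsilon_ph+3g+9gb$.
\end{enumerate}
\end{cor}

\begin{proof}
Apply Proposition \ref{prop:def} with $\Sigma=\{v:e_v\ge3\}$ and $k_0$ of transcendence degree at most $|\Sigma|$. Put $z_0=\sum_{v\notin\Sigma}e_v$ and $\kappa_0=\kappa(Y)/m$. Then $|\Sigma|\le(\delta-z_0)/3\le4h$, and $\kappa_0\le\kappa$ by Lemma \ref{lem:bc}. Riemann--Hurwitz gives $2g(U)-2\le m(|\Sigma|+2b)$, so $6g\eta/m\le\epsilon_ph+9gb$. With $\Phi=(\deg^+J^\vee-6g\eta)/m$ we therefore have
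\[
\md(C)\le\tfrac13(\delta-z_0)+\Phi+\epsilon_ph+3g+9gb .
\]
The sum of the first two terms is at most $4h$ if $\Phi\le(\kappa_0+z_0)/3$. It is at most $0.64\,\delta$ if $\Phi\le0.64\,z_0$.

If $\kappa_0=0$, then $z_0=0$ by Lemma \ref{lem:slope}(a). So $J$ is nef and $\Phi\le0$. Otherwise put $\zeta=z_0/\kappa_0$ and $l=\max(4-\zeta,2)$. Theorem \ref{thm:key} gives
\begin{equation}\label{eq:Phi}
\frac\Phi{\kappa_0}\le\frac{11\zeta-13}{12}+\max\Big(\frac{l^2}{12},\frac l{2r}\Big)+\frac3{2g-2}.
\end{equation}
When $l=4-\zeta$ and the maximum is $l^2/12$, the right side equals
\begin{equation}\label{eq:golden}
\frac{1+\zeta}3-\frac{1+\zeta-\zeta^2}{12}+\frac3{2g-2}.
\end{equation}

(a) Take $r=2$. If $\zeta\le1$, then \eqref{eq:golden} applies and is at most $(1+\zeta)/3$. Suppose $\zeta\ge1$. Then the maximum is $l/4$, and $\zeta\le2+6/(g-1)<2.05$ by Lemma \ref{lem:slope}(a). So $l\le4-\zeta+6/(g-1)$, and \eqref{eq:Phi} gives
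\[
\frac\Phi{\kappa_0}\le\frac{2\zeta}3-\frac1{12}+\frac3{g-1}\le\frac{2\zeta}3-0.06\le0.64\,\zeta .
\]

(b) The linear systems $\cW$ and $(f_*\omega)^{\ge x}$ are canonical, and $\mu_m$ acts on the pair $(Y,J)$. So they are stable under the absolute Galois group of $k(T)$. If one of them defined a map of degree $2$, the covering involution would be Galois invariant. It would then be defined over $k(T)$, since the automorphism scheme of $C$ is \'etale. So we may take $r=3$, and Lemma \ref{lem:slope}(b) gives
\[
\zeta\le\frac{11}7+\frac{48}{7\cdot399}<1.59 .
\]
Thus \eqref{eq:golden} applies, and $1+\zeta-\zeta^2>0.06>18/399$. Hence $\Phi\le(\kappa_0+z_0)/3$.
\end{proof}

\section{Double covers}\label{sec:double}

In this section $C$ has genus $g\ge400$ and an involution $\sigma$ defined over $k(T)$. We assume that the quotient $\bar C$ has genus $\gamma\ge1$. Let $\bar S\to T$ be its minimal model, with invariants $\bar h=\chi(\cO_{\bar S})-(\gamma-1)(b-1)$, $\bar\kappa$ and $\bar\delta$.

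\subsection{Invariants of the quotient}
The fixed locus of $\sigma$ on $S$ consists of a smooth curve $R$ and $\iota$ isolated points. Blow up these points to get $\tilde S$. Then $\tilde S/\sigma$ is smooth and dominates $\bar S$. Pulling back to $\tilde S$, we have
\[
\omega=R+P+E .
\]
Here $P$ is the pullback of $\omega_{\bar S/T}$, so it is nef and $P^2=2\bar\kappa$. The divisor $E$ is effective, and its support is the preimage of the exceptional locus of $\tilde S/\sigma\to\bar S$. Therefore
\begin{equation}\label{eq:RP}
\kappa\ge\omega\cdot R+\omega\cdot P,\qquad \omega\cdot P\ge2\bar\kappa .
\end{equation}
The formula for the Euler characteristic of a double cover reads $4h=8\bar h+\omega\cdot R-\iota$. With \eqref{eq:noether} and \eqref{eq:RP} it gives
\begin{equation}\label{eq:iota}
\delta+\iota\le8h+8\bar h-\omega\cdot P .
\end{equation}

\subsection{Two bounds for the number of moduli}

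\begin{prop}\label{prop:half}
We have $\md(C)\le\frac12(\delta+\iota)+3g$.
\end{prop}

\begin{proof}
If $e_v=1$, then $\sigma$ fixes the node of the fibre. Either the node is an isolated fixed point, or there are formal coordinates in which
\begin{equation}\label{eq:local}
y^2=x^2-t,\qquad \sigma(x,y)=(x,-y),
\end{equation}
with $t$ a parameter on $T$. In the second case $S/\sigma$ is smooth over $T$ near $v$. Let $z_0$ be the number of fibres of this second kind, and let $\Sigma$ consist of all other points of bad reduction. Then $|\Sigma|+z_0/2\le(\delta+\iota)/2$. By Proposition \ref{prop:def} it suffices to show $\deg^+J^\vee\le mz_0/2$.

Choose a finite cover $U'\to U$ over which $\bar C$ is semistable and the branch points of $C\to\bar C$ are rational. Let $E_2$ and $J'$ be the pullbacks of $f_*\omega_{Y/U}^2$ and $J$. We will find a nef subsheaf $Q\subset E_2$ of full rank whose image in $E_2/J'$ has at most half the length of $E_2/J'$. This suffices. Indeed $\deg^+Q^\vee=0$ and $J'^\vee\subset(Q\cap J')^\vee$, so $\deg^+J'^\vee$ is at most the length of $Q/(Q\cap J')$.

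Write $E_2=E_2^+\oplus E_2^-$ for the eigenspaces of $\sigma$. The summand $E_2^-$ is nef. It lies in $J'$, because $\sigma$ acts trivially on the fibre of $\omega^2$ at a node \eqref{eq:local}.

For the other summand, let $f'\colon Y'\to U'$ be the minimal model of $\bar C$, with relative dualizing sheaf $\omega'$ and branch sections $P_i$. Let $\cG$ be the subsheaf of $\omega'^2(\sum P_i)$ generated by $\omega'^2$ and the sheaves $\omega'^2(P_i)$. There is an exact sequence
\[
0\to\omega'^2\to\cG\to\bigoplus_i\omega'|_{P_i}\to0 .
\]
If $\gamma\ge2$, then $R^1f'_*\omega'^2=0$, so $f'_*\cG$ is an extension of nef bundles. If $\gamma=1$, then $\omega'$ is the pullback of a line bundle $\lambda$ of nonnegative degree. The connecting map is the sum of the residues, so $f'_*\cG$ is an extension of a sum of copies of $\lambda$ by $\lambda^2$. In both cases $f'_*\cG$ is nef. Pullback identifies its generic fibre with that of $E_2^+$.

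We check that $f'_*\cG\subset E_2^+$. Since $Y\to U$ is semistable, $E_2$ is the direct image of the bicanonical sheaf of any regular model of $C$ over $U'$. Choose one that dominates $Y'$. A prime divisor on it induces a divisorial valuation $w$ on $Y'$, with ramification index $j\le2$ and discrepancy $a_w\ge0$. The pullback of a generator of $\omega'^2(P_i)$ vanishes along this divisor to order
\[
2\big(j(a_w+1)-1\big)-j\,w(P_i).
\]
If $w$ is the valuation of $P_i$, then $j=2$ and the order is zero. Otherwise $a_w\ge w(P_i)$, because $P_i$ is a smooth curve on a smooth surface. So the order is always nonnegative.

Finally, near a node \eqref{eq:local} the branch sections are $x=\pm\sqrt t$. The sheaf $\cG$ is generated there by
\[
\frac{dx^2}{x\mp\sqrt t}=(x\pm\sqrt t)\Big(\frac{dx}y\Big)^2 .
\]
The map $E_2\to E_2/J'\cong\cO_{U'}/(t)$ is evaluation at $x=y=0$, so it sends $f'_*\cG$ into the ideal $(\sqrt t)$. Hence $Q=E_2^-\oplus f'_*\cG$ has the required properties.
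\end{proof}

\begin{prop}\label{prop:etale}
If $\gamma\ge2$, then $\md(C)\le\md(\bar C)+2\,\omega\cdot R+3g$.
\end{prop}

\begin{proof}
Let $R_h$ and $R_v$ be the horizontal and vertical parts of $R$. The ramification divisor of $R_h\to T$ has degree $\rho=(\omega+R)\cdot R_h$. Hence $\rho+E\cdot R_h\le2\,\omega\cdot R_h$.

Consider a point of $T$ at which $C$ has bad reduction and $\bar C$ has good reduction. Over this point, one of the following happens.
\begin{itemize}
\item The map $R_h\to T$ ramifies.
\item The image of $R_h$ in $\bar S$ is singular. Then $R_h$ meets $E$.
\item The cover ramifies along the fibre of $\bar S$. Then $R_v$ has a component of genus $\gamma\ge2$, on which $\omega$ has positive degree.
\end{itemize}
So there are at most $2\,\omega\cdot R$ such points. Adjoin them to a field of definition of $\bar C$ and take the algebraic closure $k_0$. All points of bad reduction of $C$ are rational over $k_0$. Apply Proposition \ref{prop:def} with $\Sigma$ the set of all of them. Then $J=f_*\omega^2$ is nef, so $\deg^+J^\vee=0$.
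\end{proof}

\subsection{Proofs of Theorem \ref{thm:moduli} and Corollary \ref{cor:complex}}

\begin{proof}[Proof of Theorem \ref{thm:moduli}]
By Corollary \ref{cor:key}(b) we may assume that $C$ has an involution over $k(T)$. Its quotient has genus $\gamma\ge1$, since $C$ is not hyperelliptic. By Corollary \ref{cor:key}(a) we may assume $\delta>6.25\,h$, that is, $\kappa<5.75\,h$. By Proposition \ref{prop:half} and \eqref{eq:iota} we may assume
\[
\omega\cdot P<8\bar h .
\]
If $\gamma=1$, the canonical bundle formula gives $\omega\cdot P\ge(2g-2)\bar h$, a contradiction. So $\gamma\ge2$.

Put $t=(g-1)/(2\gamma-2)$. Then $(\omega-tP)\cdot F=0$, so $(\omega-tP)^2\le0$. Together with Lemma \ref{lem:slope}(a) for $\bar S$, this gives
\begin{equation}\label{eq:squeeze}
\frac\kappa{2t}+t\bar\kappa\ \le\ \omega\cdot P\ <\ 2\,\frac{\gamma+1}{\gamma-1}\,\bar\kappa\ =\ \Big(2+\frac{8t}{g-1}\Big)\bar\kappa .
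\end{equation}
Since $\kappa\ge2\bar\kappa$ by \eqref{eq:RP}, we get $t+1/t<2+8t/399$. Hence $t<1.3$ and $\gamma\ge150$.

The left side of \eqref{eq:squeeze} is at least $\sqrt{2\kappa\bar\kappa}$. It follows that $\sqrt{2\bar\kappa/\kappa}>\frac{\gamma-1}{\gamma+1}$, and so $\omega\cdot P>\frac{\gamma-1}{\gamma+1}\kappa$. By \eqref{eq:RP},
\[
2\,\omega\cdot R\le\frac{4\kappa}{\gamma+1}\le0.027\,\kappa .
\]
Lemma \ref{lem:slope}(a) and $\bar\kappa\le\kappa/2$ give $4\bar h\le0.51\,\kappa$ and $0.64\,\bar\delta\le0.653\,\kappa$. In particular $\bar h\le h$. Now apply Corollary \ref{cor:key}(a) to $\bar C$, and then Proposition \ref{prop:etale}. We obtain
\[
\md(C)\le0.68\,\kappa+\epsilon_ph+6g+9gb ,
\]
and $0.68\,\kappa\le3.91\,h$.
\end{proof}

\begin{proof}[Proof of Corollary \ref{cor:complex}]
Spread out $T$ and the family over a finitely generated $\mathbb Z$-algebra. The hypotheses are constructible conditions. So for all large $p$ we get a family of the same dimension and with the same properties over $\overline\Fb_p$. As its isomorphism classes are finite, the number of moduli of the generic member of a component is the dimension of that component. Apply Theorem \ref{thm:moduli} and let $p\to\infty$.
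\end{proof}

\section{Enumeration of curves over global function fields}\label{sec:enum}

We return to $K=\Fb_q(T)$, with $T$ of genus $b$, and we assume $g\ge400$ and $p>4g$.

\subsection{From dimensions to point counts}

\begin{prop}\label{prop:upper}
There is a constant $c(g)$, depending only on $g$, such that the number of non-hyperelliptic curves of genus $g$ and height $h$ over $K$ is
\[
\ll_{g,K}\ c(g)^h\,q^{(4+\epsilon_p)h}.
\]
\end{prop}

\begin{proof}
Let $C$ be such a curve and let $f\colon X\to T$ be its relative canonical model. The sheaf $\omega^5$ is relatively very ample. This follows from the very ampleness of $5K$ on canonical surfaces \cite{Eke,CFHR}, after a base change of genus at least $2$ branched at smooth fibres. The bundle $f_*\omega^5$ is nef, of rank $9g-9$ and degree at most $121h$.

The fibres of $X$ are points of a fixed Hilbert scheme of $\bP^{9g-10}$. Embed it by Pl\"ucker coordinates, using forms of a large degree $n_0$, in the projective space of a polynomial representation $\Lambda$ of $\mathrm{GL}_{9g-9}$. The number $n_0$, the representation $\Lambda$ and the degree of the equations of the image depend only on $g$.

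Let $\cE$ be a bundle isomorphic to $f_*\omega^5$, and let $\cP$ be a line bundle isomorphic to $\det f_*\omega^{5n_0}$. Then $\deg\cP=O_g(h)$. The number of bundles on $T$ of a given Harder--Narasimhan type is bounded in terms of $T$ and the rank. So the number of possible pairs $(\cE,\cP)$ is bounded by a polynomial in $h$. We fix one pair.

Let $V\subset\Hom(\Lambda(\cE),\cP)$ be the closed set of maps which generically satisfy the equations of the Hilbert scheme. The ambient affine space has dimension $O_g(h+1)$, because $\cE$ is nef. By B\'ezout's inequality \cite{Hei}, the degrees of the geometric components of $V$ add up to at most $c_1(g)^{h+1}$.

Each isomorphism $\cE\cong f_*\omega^5$ gives a point of $V(\Fb_q)$, up to a scalar. Two isomorphisms give proportional points only if they differ by an automorphism of the pair $(X,\omega^5)$. There are $O_{g,q}(1)$ such automorphisms, and the proportion of units in $\operatorname{End}\cE$ is bounded below in terms of the rank. So $C$ gives $\gg q^{\dim\Aut\cE}$ points of $V(\Fb_q)$.

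Let $V'$ be a geometric component of $V$ through one of these points. Its generic point is a flat deformation $X'\subset\bP(\cE)$ of $X$ over $T$. Rational double points deform to rational double points, and being non-hyperelliptic is an open condition. So $X'$ is the relative canonical model of a non-hyperelliptic curve $C'$, and $h(C')=h$ since $\chi(\cO)$ is constant. Also $\cE\to f_*\cO_{X'}(1)$ is an isomorphism. Thus the generic point of $V'$ is determined by $C'$, the line bundle $\cO_{X'}(1)$, this isomorphism and one scalar. The Picard scheme of $X'$ has dimension at most $g+b$. Hence
\[
\dim V'\le\md(C')+g+b+\dim\Aut\cE+1 .
\]
An affine variety $V'$ over $\overline\Fb_q$ has at most $\deg V'\cdot q^{\dim V'}$ points with coordinates in $\Fb_q$. The proposition now follows from Theorem \ref{thm:moduli}.
\end{proof}

\subsection{Hyperelliptic and bielliptic curves}
Let $\cL$ be a line bundle of degree $n$ on $T$, and fix at least two positive weights $\lambda_i$. As in \cite{BPS}, call a tuple of sections $a_i\in H^0(\cL^{\lambda_i})$ \emph{minimal} if there is no point where every $a_i$ vanishes to order at least $\lambda_i$. By M\"obius inversion, the proportion of minimal tuples tends to $1/\zeta_K(\sum\lambda_i)$ as $n\to\infty$. A fixed nonzero polynomial over $K$ vanishes on a proportion of tuples tending to zero.

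We also use that $h(C)\le\deg f_*\omega_{X/T}$ for any flat projective Gorenstein model $X$ of $C$. This follows from the trace map of a resolution of $X$.

\begin{prop}\label{prop:lower}
As $B\to\infty$, there are $\gg B^{4+6/g}$ hyperelliptic curves and $\gg B^4$ non-hyperelliptic curves of genus $g$ over $K$ with $q^{h(C)}\le B$.
\end{prop}

\begin{proof}
Consider the curves
\[
y^2=x^{2g+1}+a_2x^{2g-1}+\dots+a_{2g+1},\qquad a_i\in H^0(\cL^{2i}),
\]
with $(a_i)$ minimal and with nonzero discriminant. There are $\gg q^{(4g^2+6g)n}$ such tuples. A curve and a choice of Weierstrass point determine the tuple up to the action of $\Fb_q^\times$. For this model $f_*\omega=\bigoplus_{i=1}^g\cL^{2i-1}$, so $h\le g^2n$. This gives the first bound.

Next fix an elliptic curve $E_0/\Fb_q$ and a line bundle $\cA$ of degree $g-1$ on it. A section of $\cA^2\boxtimes\cL^2$ on $E_0\times T$ is a tuple of $2g-2$ sections of $\cL^2$. So there are $\gg q^{4(g-1)n}$ sections whose divisor contains no fibre over $T$ and is generically \'etale over $T$. Each defines a double cover of genus $g$ with $f_*\omega=\cO\oplus\cL^{\oplus(g-1)}$, so $h\le(g-1)n$. These curves are not hyperelliptic, by the Castelnuovo--Severi inequality.

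It remains to see that each curve arises boundedly many times. It has boundedly many involutions. An automorphism of the curve $(E_0)_K$ carrying one of our divisors to another preserves the class of $\cA^2\boxtimes\cL^2$. Since $\deg\cA\ne0$, it is defined over $\Fb_q$.
\end{proof}

The second construction works over $\mathbb C$ as well. It shows that the constant $4$ in Corollary \ref{cor:complex} cannot be lowered.

\begin{proof}[Proof of Theorem \ref{thm:count}]
Choose $p_0>4g$ with $72g^2/p_0\le\varepsilon/2$ and $c(g)\le p_0^{\varepsilon/2}$. Summing Proposition \ref{prop:upper} over $0\le h\le\log_qB$ gives the upper bound. Proposition \ref{prop:lower} gives the lower bounds.
\end{proof}

\end{document}
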